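\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\numberwithin{figure}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{que}{Question}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{From Lieb's triple matrix inequality to a six-party entropy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 81P17, 15A45; Secondary 81P45, 94A17}
\keywords{Von Neumann entropy, strong subadditivity, quantum entropy cone, trace inequalities, partial transpose}

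\begin{abstract}
We prove that every finite-dimensional quantum state on six systems $A,B,C,D,E,F$ satisfies
\[
I(A:C)+I(B:D)\le S(AB)+I(C:D)+\delta(A,C;E,F)+\delta(B,D;E,F),
\]
where $\delta(A,C;E,F)=I(AE:CF)-\frac12 I(A:F)-\frac12 I(C:E)$, and that this inequality does not follow from strong subadditivity and weak monotonicity. Thus for every $n\ge6$ the closed cone of $n$-party entropy vectors is strictly smaller than the cone defined by those inequalities. This answers a question of Pippenger for all numbers of parties other than four and five. The inequality is trivial for the Shannon entropy. The proof uses a variational functional built from the partial transpose, which is bounded from below by Lieb's triple matrix inequality and from above by the Data Processing Inequality.
\end{abstract}

\maketitle

\section{Introduction}

The paper in which Lieb settled the Wigner-Yanase-Dyson conjecture \cite{Lieb73} also contains his \emph{triple matrix inequality}. From these results Lieb and Ruskai \cite{LR73} obtained the \emph{strong subadditivity} and the \emph{weak monotonicity} of the von Neumann entropy: for every state on a family $N$ of systems and all $I,J\subset N$,
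\begin{align}
S(I)+S(J)&\ge S(I\cup J)+S(I\cap J),\label{eq:ssa}\\
S(I)+S(J)&\ge S(I\setminus J)+S(J\setminus I).\label{eq:wm}
\end{align}
We call these the \emph{basic inequalities}. They are equivalent to the Data Processing Inequality for the relative entropy.

\smallskip
One line of work since then has asked which other quantities obey data processing. For the $\alpha$-$z$ R\'enyi relative entropies it was completed by Zhang \cite{Zhang20}, who used a variational method to reduce the Carlen-Frank-Lieb conjecture to the theorems of Lieb and Ando. A second line asks whether the von Neumann entropy itself obeys any further linear law. Lieb already looked for one \cite{Lieb75}, and Pippenger posed the problem explicitly.

\begin{que}\cite{Pippenger03}\label{que}
Does every linear inequality that holds for the entropies of all $n$-party quantum states follow from the basic inequalities?
\end{que}

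The answer is yes for $n\le3$ \cite{Pippenger03}. For the Shannon entropy, the analogous question has a negative answer for $n\ge4$ \cite{ZY98,Matus07}. In the quantum case there are further inequalities for states on which certain conditional mutual informations vanish exactly \cite{LW05,CLW12}, and for stabilizer states \cite{LMRW13,GW13} and holographic states \cite{BNOSSW15}. There are also non-homogeneous constraints near the origin \cite{CDW23}. None of these results decides Question \ref{que}. Nor can one simply import the classical inequalities: recent work of Sun \cite{Sun26} and of Fanizza \cite{Fanizza26} shows that quantum states violate some of them.

\smallskip
In this paper we answer Question \ref{que} negatively for $n\ge6$. For a state on four systems $A,C,E,F$ put
\begin{equation}\label{eq:delta}
\delta(A,C;E,F):=I(AE:CF)-\tfrac12I(A:F)-\tfrac12I(C:E).
\end{equation}
By the chain rule,
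\[
2\delta(A,C;E,F)=I(A:C|E)+I(A:C|F)+I(E:CF|A)+I(F:AE|C),
\]
so $\delta\ge0$. It vanishes, for example, when the four systems hold copies of one classical random variable.

\begin{thm}\label{thm:main}
Every state on six systems $A,B,C,D,E,F$ satisfies
\begin{equation}\label{eq:main}
I(A:C)+I(B:D)\le S(AB)+I(C:D)+\delta(A,C;E,F)+\delta(B,D;E,F).
\end{equation}
\end{thm}

\begin{thm}\label{thm:independent}
There is a function on the subsets of $\{A,B,C,D,E,F\}$ that satisfies all the basic inequalities and violates \eqref{eq:main}. Consequently, for every $n\ge6$, the closure of the set of $n$-party entropy vectors is a proper subset of the cone defined by the basic inequalities.
\end{thm}

To see what \eqref{eq:main} says, note that the basic inequalities give
\[
I(A:C)+I(B:D)-I(C:D)\le I(AB:CD)\le2S(AB).
\]
For the Shannon entropy the factor $2$ can be replaced by $1$, so \eqref{eq:main} is trivial. For quantum states the factor $2$ is needed, as two Bell pairs on $AC$ and $BD$ show. Theorem \ref{thm:main} removes this factor when the correlations in each pair are shared with two further systems. The price for imperfect sharing is linear in $\delta$ and independent of the dimensions. Equality holds in \eqref{eq:main} when all six systems hold copies of one random variable.

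The same proof treats any number of pairs, and the extensions of the different pairs need not be compatible with each other.

\begin{thm}\label{thm:general}
Let $\rho$ be a state on $A_1\cdots A_kC_1\cdots C_k$. For each $i$, let $\sigma_i$ be a state on $A_iC_iE_iF_i$ whose marginal on $A_iC_i$ is $\rho_{A_iC_i}$. Then
\[
S(C_1\cdots C_k)_\rho-S(A_1\cdots A_k)_\rho\le\sum_{i=1}^k\Big(S(C_i|A_i)_\rho+\delta(A_i,C_i;E_i,F_i)_{\sigma_i}\Big).
\]
\end{thm}

As in \cite{CL08,Zhang20}, our method is variational. We introduce a functional $\Theta$ of a bipartite state, defined as an infimum over positive definite matrices, and compare it with entropies from both sides. Its key property is that it is subadditive on \emph{arbitrary} joint states, however the pairs are correlated. The property is immediate from the definition of $\Theta$, and it is what takes us beyond the basic inequalities.

\smallskip
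Section \ref{sect:background} contains background on entropy cones, the partial transpose and typical projections. Section \ref{sect:proofs} contains the proofs of the three theorems.

\smallskip
All Hilbert spaces are finite-dimensional, and a system is denoted by the same letter as its Hilbert space. Logarithms are natural. We write $S(A)=-\Tr\rho_A\log\rho_A$, $S(C|A)=S(AC)-S(A)$, $I(A:C)=S(C)-S(C|A)$ and $I(A:C|E)=S(C|E)-S(C|AE)$. The operator norm is $\|\cdot\|$, the Schatten norms are $\|\cdot\|_p$, and $\one$ is the identity matrix. Tensor factors $\one$ are often omitted. For a matrix $T$ on $A\otimes C$, we denote by $T^\Gamma$ its partial transpose on $C$ in a fixed orthonormal basis. Composite systems carry the product bases.

\smallskip
Question \ref{que} is not settled here for $n=4$ and $n=5$. Remark \ref{rem:five} gives an estimate that would suffice for $n=5$.

\section{Background}\label{sect:background}

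The \emph{entropy vector} of a state on a family $N$ of $n$ systems is the function $I\mapsto S(I)$ on the subsets of $N$. The closure $\overline{\Sigma}{}^*_n$ of the set of entropy vectors is a convex cone \cite{Pippenger03}. It is contained in the polyhedral cone $\Sigma_n$ of all functions $h$ with $h(\emptyset)=0$ that satisfy \eqref{eq:ssa} and \eqref{eq:wm}. Question \ref{que} asks whether $\overline{\Sigma}{}^*_n=\Sigma_n$.

Linden and Winter \cite{LW05} showed that $\Sigma_4$ contains rays on which no nonzero entropy vector lies. They used the structure of states with vanishing conditional mutual information \cite{HJPW04}. That structure is not stable under perturbation uniformly in the dimension \cite{ILW08,CSW12}, so their argument does not exclude these rays from the closure. We do not use any structure theorem.

\smallskip
We will test membership in $\Sigma_n$ by the following known criterion. For a set function $h$, write $h(i|K)=h(K\cup\{i\})-h(K)$ and $h(i:j|K)=h(i|K)-h(i|K\cup\{j\})$.

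\begin{prop}\cite{Pippenger03}\label{prop:elementary}
A function $h$ with $h(\emptyset)=0$ belongs to $\Sigma_n$ provided that
\begin{enumerate}
\item $h(i:j|K)\ge0$ for all distinct $i,j\in N$ and all $K\subset N\setminus\{i,j\}$;
\item $h(i|K)+h(i|K')\ge0$ whenever $N\setminus\{i\}$ is the disjoint union of $K$ and $K'$.
\end{enumerate}
\end{prop}

\begin{proof}
Add an element $0$ and put $h(I\cup\{0\}):=h(N\setminus I)$. The extended function is invariant under complementation in $N\cup\{0\}$. So (1) and (2) say that $h(i:j|K)\ge0$ for all admissible $i,j,K$ in $N\cup\{0\}$, which means that the extension is submodular. Submodularity for the sets $I,J$ is \eqref{eq:ssa}, and for the sets $I,(N\setminus J)\cup\{0\}$ it is \eqref{eq:wm}.
\end{proof}

The partial transpose has been used to detect entanglement since Peres \cite{Peres96}. The functional $\Theta$ below is modelled on the Rains bound \cite{Rains01}, with the trace norm of the partial transpose replaced by a norm of the kind used by Holevo and Werner \cite{HW01}. The quantity $\delta$ resembles the expressions that define squashed entanglement \cite{CW04} and the conditional entanglement of mutual information \cite{YHW08}. We need only the following standard fact about $\Gamma$.

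\begin{prop}\label{prop:transpose}
If $X\ge0$ on $A\otimes C$, then $\|X^\Gamma\|\le\|\Tr_AX\|$.
\end{prop}

\begin{proof}
The maps $x\mapsto(\Tr x)\one\pm x^{\mathsf T}$ are completely positive, since their Choi matrices are the identity plus or minus the flip. Applying them on $A$ shows that the partial transpose of $X$ on $A$ lies between $-\one\otimes\Tr_AX$ and $\one\otimes\Tr_AX$. That matrix is the full transpose of $X^\Gamma$, so it has the same norm as $X^\Gamma$.
\end{proof}

Finally we recall typical projections \cite{Schumacher95}. Fix a multipartite state $\sigma$. Call a sequence of contractions $Z_m$ on $m$ copies of the systems \emph{typical} if
\[
\big\|(\one-Z_m)(\sigma^{\otimes m})^{1/2}\big\|_2\to0\qquad(m\to\infty).
\]
By the triangle inequality, a product of finitely many typical sequences is typical. Every typical sequence satisfies $\Tr\sigma^{\otimes m}Z_m\to1$. From now on the index $m$ is suppressed, and $\Tr_X$ traces out all $m$ copies of $X$.

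\begin{prop}\label{prop:typical}
Let $X,Y$ be two disjoint subsystems and let $\gamma>0$. There is a typical sequence of positive contractions $P$ on $(X\otimes Y)^{\otimes m}$ with
\[
\|\Tr_YP\|\le e^{m(S(Y|X)+2\gamma)},\qquad\|\Tr_XP\|\le e^{m(S(X|Y)+2\gamma)}.
\]
\end{prop}

\begin{proof}
For $Z\in\{X,Y,XY\}$, let $\Pi_Z$ be the spectral projection of $\sigma_Z^{\otimes m}$ for the interval $[e^{-m(S(Z)+\gamma)},e^{-m(S(Z)-\gamma)}]$. It is typical by the law of large numbers. Hence $P:=(\Pi_X\otimes\Pi_Y)\Pi_{XY}(\Pi_X\otimes\Pi_Y)$ is typical, and
\[
\Tr_YP\le\Pi_X(\Tr_Y\Pi_{XY})\Pi_X\le e^{m(S(XY)+\gamma)}\Pi_X\sigma_X^{\otimes m}\Pi_X\le e^{m(S(Y|X)+2\gamma)}\one.
\]
The second bound follows by exchanging $X$ and $Y$.
\end{proof}

\section{The proofs}\label{sect:proofs}

We rely on two classical results. The first is Lieb's triple matrix inequality \cite{Lieb73}, in the form given by Sutter, Berta and Tomamichel \cite{SBT17}. The second is the Data Processing Inequality for the partial trace \cite{LR73,Lindblad75}.

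\begin{lem}\label{lem:classical}
\leavevmode
\begin{enumerate}
\item For positive definite matrices $T,W,X$,
\[
\Tr e^{\log T+\log W+\log X}\le\int_\real\Tr\big(T\,W^{\frac{1+it}{2}}XW^{\frac{1-it}{2}}\big)\beta(t)\,dt,
\]
where $\beta(t)=\frac{\pi}{2}(\cosh\pi t+1)^{-1}$ is a probability density.
\item For a state $\sigma$ and a positive definite matrix $G$ on $X\otimes Y$,
\[
-S(X)-\Tr\sigma_X\log(\Tr_YG)\le-S(XY)-\Tr\sigma\log G.
\]
\end{enumerate}
\end{lem}

For a Hermitian matrix $T$ on $A\otimes C$ define
\begin{equation}\label{eq:N}
\N(T):=\inf\big\{\|\Tr_CY\|:\ -Y\le T^\Gamma\le Y\big\}.
\end{equation}
Every admissible $Y$ is positive semi-definite. Clearly $\N$ is positively homogeneous and subadditive, and $\N(\one)\le\dim C$. For a state $\rho$ on $A\otimes C$ define
\begin{equation}\label{eq:Theta}
\Theta(C|A)_\rho:=\inf_{T>0}\big\{\log\N(T)-\Tr\rho\log T\big\}.
\end{equation}

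\begin{thm}\label{thm:Theta}
The functional $\Theta$ has the following properties.
\begin{enumerate}
\item $\Theta(C|A)_\rho\ge S(C)_\rho-S(A)_\rho$.
\item For every state $\rho$ on $ABCD$,
\[
\Theta(CD|AB)_\rho\le\Theta(C|A)_\rho+\Theta(D|B)_\rho.
\]
\item For every state $\sigma$ on $ACEF$,
\[
\limsup_{m\to\infty}\frac1m\Theta(C^{\otimes m}|A^{\otimes m})_{\sigma^{\otimes m}}\le S(C|A)_\sigma+\delta(A,C;E,F)_\sigma.
\]
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general} given Theorem \ref{thm:Theta}]
Apply (1) to $\rho^{\otimes m}$, and then apply (2) $k-1$ times. This gives
\[
m\big(S(C_1\cdots C_k)_\rho-S(A_1\cdots A_k)_\rho\big)\le\sum_{i=1}^k\Theta(C_i^{\otimes m}|A_i^{\otimes m})_{\rho^{\otimes m}}.
\]
The $i$-th summand depends only on $\rho_{A_iC_i}$, which is also a marginal of $\sigma_i$. Dividing by $m$ and using (3) proves Theorem \ref{thm:general}.

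For Theorem \ref{thm:main} take $k=2$, the state $\rho_{ABCD}$, and the extensions $\sigma_1=\rho_{ACEF}$ and $\sigma_2=\rho_{BDEF}$. The resulting inequality is \eqref{eq:main}, because
\[
S(CD)-S(C|A)-S(D|B)=I(A:C)+I(B:D)-I(C:D).\qedhere
\]
\end{proof}

We prove Theorem \ref{thm:Theta} in three steps.

\smallskip
\textbf{Step 1:} The lower bound. As in the proof of strong subadditivity in \cite{LR73}, we insert marginals of the state into the triple matrix inequality.

\begin{proof}[Proof of Theorem \ref{thm:Theta} (1)]
Fix $T>0$ and $Y$ with $-Y\le T^\Gamma\le Y$. We must show that
\begin{equation}\label{eq:step1}
\Tr\rho\log T+S(C)-S(A)\le\log\|\Tr_CY\|.
\end{equation}
By continuity we may assume $\rho>0$. Put $W=\rho_A\otimes\rho_C^{-1}$. The left side of \eqref{eq:step1} equals $\Tr\rho(\log T+\log W)$. By the Gibbs variational principle and Lemma \ref{lem:classical} (1), it is at most
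\[
\log\Tr e^{\log T+\log W+\log\rho}\le\log\int_\real\Tr\big(T\,a_tX_ta_t^*\big)\beta(t)\,dt,
\]
where
\[
a_t=\rho_A^{\frac{1+it}{2}},\qquad X_t=\rho_C^{-\frac{1+it}{2}}\rho\,\rho_C^{-\frac{1-it}{2}}.
\]
We have $X_t\ge0$ and $\Tr_AX_t=\one$. So $\|X_t^\Gamma\|\le1$ by Proposition \ref{prop:transpose}. Since $a_t$ acts on $A$ only,
\[
\Tr\big(Ta_tX_ta_t^*\big)=\Tr\big(a_t^*T^\Gamma a_t\,X_t^\Gamma\big)\le\|a_t^*T^\Gamma a_t\|_1.
\]
The matrix $a_t^*T^\Gamma a_t$ is the difference of the positive semi-definite matrices $\frac12a_t^*(Y\pm T^\Gamma)a_t$. Its trace norm is therefore at most
\[
\Tr a_t^*Ya_t=\Tr(\rho_A\Tr_CY)\le\|\Tr_CY\|.
\]
This proves \eqref{eq:step1}.
\end{proof}

\textbf{Step 2:} Subadditivity.

\begin{proof}[Proof of Theorem \ref{thm:Theta} (2)]
Let $T_1>0$ act on $AC$ and let $T_2>0$ act on $BD$. If $-Y_i\le T_i^\Gamma\le Y_i$ for $i=1,2$, then
\[
Y_1\otimes Y_2\pm T_1^\Gamma\otimes T_2^\Gamma=\tfrac12(Y_1+T_1^\Gamma)\otimes(Y_2\pm T_2^\Gamma)+\tfrac12(Y_1-T_1^\Gamma)\otimes(Y_2\mp T_2^\Gamma)\ge0.
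\]
Hence $\N(T_1\otimes T_2)\le\N(T_1)\N(T_2)$. Moreover
\[
\Tr\rho\log(T_1\otimes T_2)=\Tr\rho_{AC}\log T_1+\Tr\rho_{BD}\log T_2.
\]
It remains to take the infimum over $T_1$ and $T_2$.
\end{proof}

\textbf{Step 3:} The upper bound. We need a good trial matrix in \eqref{eq:Theta}, and the following estimate provides it. This is the only place where the two additional systems are used.

\begin{lem}\label{lem:key}
Let $P,Q,K,L$ be nonzero positive contractions on $AE$, $CF$, $AF$, $CE$, respectively, and put
\[
T:=\Tr_{EF}\big[(P\otimes Q)(K\otimes L)(P\otimes Q)\big].
\]
Then
\[
\N(T)\le\|\Tr_EP\|\,\Big(\|\Tr_FK\|\,\|\Tr_CQ\|\,\|\Tr_CL\|\,\|\Tr_FQ\|\Big)^{1/2}.
\]
\end{lem}

The matrix $T$ is a contraction of six tensors with four indices each. The proof splits them into the two disjoint chains of Figure \ref{fig:chains}. Each chain joins an $A$-index on one side to the $C$-index on the opposite side, which is what a factorization of $T^\Gamma$ requires.

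\begin{figure}[h]
\centering
\begin{tikzpicture}[v/.style={circle,draw,fill=white,minimum size=7mm,inner sep=0pt}]
\node[v] (Pl) at (0,2) {$P$};
\node[v] (Ql) at (0,0) {$Q$};
\node[v] (K) at (3,2) {$K$};
\node[v] (L) at (3,0) {$L$};
\node[v] (Pr) at (6,2) {$P$};
\node[v] (Qr) at (6,0) {$Q$};
\draw[gray] (Pl)--(L) (Ql)--(K) (K)--(Pr) (L)--(Qr);
\draw[gray] (Pl) to[bend left=22] (Pr);
\draw[gray] (Ql) to[bend right=22] (Qr);
\draw[very thick] (Pl)--(K) (K)--(Qr);
\draw[very thick] (Pl)--(-1,2) node[left] {$a$};
\draw[very thick] (Qr)--(7,0) node[right] {$c'$};
\draw[very thick,dashed] (Pr)--(L) (L)--(Ql);
\draw[very thick,dashed] (Pr)--(7,2) node[right] {$a'$};
\draw[very thick,dashed] (Ql)--(-1,0) node[left] {$c$};
\end{tikzpicture}
\caption{The solid chain is $U$, the dashed chain is $\overline V$, and the six grey edges form the index $\omega$.}\label{fig:chains}
\end{figure}

\begin{proof}
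We begin with an observation. Let $Z$ be a positive contraction on $X\otimes Y$, with entries $Z(xy;x'y')$. For any vector $(\xi_x)$,
\begin{equation}\label{eq:contract}
\sum_{y,x',y'}\Big|\sum_x\overline{\xi_x}\,Z(xy;x'y')\Big|^2=\langle\xi,(\Tr_YZ^2)\xi\rangle\le\|\Tr_YZ\|\,\|\xi\|^2.
\end{equation}
Since $Z$ is Hermitian, the same bound holds if we contract the index $x'$ instead of $x$. If we contract $y$ or $y'$, it holds with $\|\Tr_XZ\|$ in place of $\|\Tr_YZ\|$.

Use the letters $a,c,x,y$ for indices of $A,C,E,F$, respectively. Then
\begin{align*}
T(ac;a'c')=\sum\ &P(ax;a_1x_1)\,Q(cy;c_1y_1)\,K(a_1y_1;a_2y_2)\\
&\times L(c_1x_1;c_2x_2)\,P(a_2x_2;a'x)\,Q(c_2y_2;c'y),
\end{align*}
where the sum runs over the ten repeated indices. Collect six of them as $\omega=(x,y,x_1,y_1,a_2,c_2)$, and define rectangular matrices $U,V$ by
\begin{align*}
U(ac';\omega)&=\sum_{a_1,y_2}P(ax;a_1x_1)\,K(a_1y_1;a_2y_2)\,Q(c_2y_2;c'y),\\
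\overline{V(a'c;\omega)}&=\sum_{x_2,c_1}P(a_2x_2;a'x)\,L(c_1x_1;c_2x_2)\,Q(cy;c_1y_1).
\end{align*}
Since $T^\Gamma(ac';a'c)=T(ac;a'c')$, we have $T^\Gamma=UV^*$.

Let $\xi$ be a unit vector in $A$. Then
\[
\langle\xi,(\Tr_CUU^*)\xi\rangle=\sum_{c',\omega}\Big|\sum_a\overline{\xi_a}\,U(ac';\omega)\Big|^2.
\]
We bound this by three uses of \eqref{eq:contract}. Contract the index $a$ of $P$ with $\xi$. For each fixed $(x,x_1)$ the result is a vector indexed by $a_1$, which we contract with $K$. For each fixed $(x,x_1,y_1,a_2)$ the new result is a vector indexed by $y_2$, which we contract with $Q$. Summing the squared norms at each stage gives
\[
\|\Tr_CUU^*\|\le u:=\|\Tr_EP\|\,\|\Tr_FK\|\,\|\Tr_CQ\|.
\]
For $V$ we contract, in this order, the index $a'$ of $P$, the index $x_2$ of $L$ and the index $c_1$ of $Q$. This gives
\[
\|\Tr_CVV^*\|\le v:=\|\Tr_EP\|\,\|\Tr_CL\|\,\|\Tr_FQ\|.
\]

The matrix $T^\Gamma$ is Hermitian, so $T^\Gamma=\frac12(UV^*+VU^*)$. Hence
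\[
\pm T^\Gamma\le\tfrac12\big(\lambda UU^*+\lambda^{-1}VV^*\big)
\]
for every $\lambda>0$. The choice $\lambda=\sqrt{v/u}$ yields $\N(T)\le\sqrt{uv}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Theta} (3)]
Fix $\gamma>0$. Let $P,Q,K,L$ be the typical sequences that Proposition \ref{prop:typical} gives for the pairs $AE$, $CF$, $AF$, $CE$. They are nonzero for large $m$. The sequence
\[
G:=(P\otimes Q)(K\otimes L)(P\otimes Q)
\]
is typical, and $0\le G\le\one$. By Lemma \ref{lem:key}, $\N(\Tr_{EF}G)\le e^{m(b+6\gamma)}$, where
\[
b:=S(E|A)+\tfrac12\big(S(F|A)+S(C|F)+S(C|E)+S(F|C)\big).
\]

To obtain a positive definite trial matrix, choose $\ell>0$ with
\[
e^{-\ell}\dim(C\otimes E\otimes F)\le e^{b},
\]
and put $G':=G+e^{-m\ell}\one$ and $T:=\Tr_{EF}G'$. Subadditivity of $\N$ gives
\begin{equation}\label{eq:normT}
\log\N(T)\le m(b+6\gamma)+\log2.
\end{equation}
By convexity, $-\log(x+e^{-m\ell})\le m\ell(1-x)$ for $0\le x\le1$. Therefore
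\[
-\Tr\sigma^{\otimes m}\log G'\le m\ell\big(1-\Tr\sigma^{\otimes m}G\big)=o(m).
\]
Lemma \ref{lem:classical} (2) now gives
\begin{equation}\label{eq:logT}
-\Tr\sigma_{AC}^{\otimes m}\log T\le-m\,S(EF|AC)+o(m).
\end{equation}

Add \eqref{eq:normT} and \eqref{eq:logT}, divide by $m$, and let $m\to\infty$ and then $\gamma\to0$. The upper limit in (3) is thus at most $b-S(EF|AC)$. Finally,
\begin{align*}
b-S(EF|AC)-S(C|A)&=S(AE)+S(CF)-S(ACEF)\\
&\quad+\tfrac12\big(S(AF)-S(A)-S(F)\big)\\
&\quad+\tfrac12\big(S(CE)-S(C)-S(E)\big),
\end{align*}
and the right side is $\delta(A,C;E,F)$.
\end{proof}

It remains to show that \eqref{eq:main} is not a consequence of the basic inequalities. We write down an explicit set function. As in \cite{CLW12}, a term proportional to cardinality takes care of part of weak monotonicity.

\begin{proof}[Proof of Theorem \ref{thm:independent}]
Write a subset of $\{A,B,C,D,E,F\}$ as $Y\cup X$, with $Y\subset\{A,B\}$ and $X\subset\{C,D,E,F\}$. Let $\kappa(X)$ count how many of the three sets $CDE$, $CDF$, $CDEF$ are contained in $X$. Define
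\[
h(Y\cup X):=f_Y(X)+42|X|-12\kappa(X),
\]
with $f_Y$ given by the table below. The row is determined by $X\cap\{C,D\}$. The three numbers in a cell are the values for $|X\cap\{E,F\}|=0,1,2$. The last two columns are $h(A|X)=f_A(X)-f_\emptyset(X)$ and $h(A|BX)=f_{AB}(X)-f_B(X)$.
\[
\begin{array}{c|cccc|cc}
&f_\emptyset&f_A&f_B&f_{AB}&h(A|X)&h(A|BX)\\\hline
\emptyset&0,3,3&5,5,5&5,5,5&5,5,5&5,2,2&0,0,0\\
C&3,3,3&5,5,5&6,5,4&5,4,3&2,2,2&-1,-1,-1\\
D&3,3,3&6,5,4&5,5,5&5,4,3&3,2,1&0,-1,-2\\
CD&6,6,6&6,6,6&6,6,6&5,5,4&0,0,0&-1,-1,-2
\end{array}
\]
We have $h(\emptyset)=0$, and $h$ is invariant under the simultaneous exchange $A\leftrightarrow B$, $C\leftrightarrow D$. We check the conditions of Proposition \ref{prop:elementary}.

\smallskip
\emph{Conditions involving $A$ or $B$.} By symmetry we may take $i=A$. The table shows that $h(A|X)$ and $h(A|BX)$ do not increase when $X$ grows, and that $h(A|BX)\le h(A|X)$. This is condition (1). For condition (2), let $X'=\{C,D,E,F\}\setminus X$. In the rows $\emptyset,C,D,CD$ the values of $h(A|X)+h(A|BX')$ are, respectively,
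\[
(3,1,1),\qquad(0,1,2),\qquad(2,1,0),\qquad(0,0,0).
\]

\smallskip
\emph{Condition (1) for $i,j\in\{C,D,E,F\}$.} Write $K=Y\cup X$ and $Z=X\cup\{i,j\}$. Then
\[
h(i:j|K)=f_Y(i:j|X)+12r,
\]
where $r$ counts those of the sets $CDE$, $CDF$, $CDEF$ that contain $\{i,j\}$ and are contained in $Z$. If $Z$ is one of these three sets, then $r\ge1$. This suffices, because $f_Y$ takes values in $[0,6]$. Otherwise $Z=CD$, or $Z$ is contained in $CEF$ or in $DEF$, and we show that $f_Y(i:j|X)\ge0$.
\begin{itemize}
\item If $Z=CD$, the table gives $f_Y(C:D|\emptyset)=0$ for all four $Y$.
\item If $\{i,j\}=\{E,F\}$, we need the triples in the rows $\emptyset,C,D$ to be concave sequences. They are $(0,3,3)$ or arithmetic progressions.
\item If $i\in\{C,D\}$ and $j\in\{E,F\}$, we need row $i$ minus row $\emptyset$ to be a non-increasing triple. The differences that occur are $(3,0,0)$, $(0,0,0)$, $(1,0,-1)$ and $(0,-1,-2)$.
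\end{itemize}

\smallskip
\emph{Condition (2) for $i\in\{C,D,E,F\}$.} For every $K$ not containing $i$ we have $h(i|K)\ge42-6-3\cdot12=0$.

\smallskip
Thus $h\in\Sigma_6$. On the sets that occur in \eqref{eq:main} the function $\kappa$ vanishes, and the terms $42|X|$ cancel in every mutual information. Computing mutual informations with $h$ in place of $S$, we find
\[
I(A:C)=I(AE:CF)=I(A:F)=I(C:E)=3,
\]
and likewise with $B,D$ in place of $A,C$. So both $\delta$-terms vanish. Also $I(C:D)=0$ and $h(AB)=5$. Hence \eqref{eq:main} would read $6\le5$.

For $n\ge6$, the function $I\mapsto h(I\cap\{A,B,C,D,E,F\})$ belongs to $\Sigma_n$ and still violates \eqref{eq:main}. By Theorem \ref{thm:main} and continuity, \eqref{eq:main} holds on $\overline{\Sigma}{}^*_n$. Therefore $\overline{\Sigma}{}^*_n\ne\Sigma_n$.
\end{proof}

\begin{rem}
The constrained inequality of Linden and Winter \cite{LW05} states that
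\[
I(E:C|F)=I(F:C|E)=I(E:F|D)=0\quad\Longrightarrow\quad I(C:D)\ge I(C:EF).
\]
The function $h$ violates it, so it was already known that $h$ is not an entropy vector. Theorem \ref{thm:main} shows that $h$ is not a limit of entropy vectors either.
\end{rem}

\begin{rem}\label{rem:five}
Suppose that Theorem \ref{thm:Theta} (3) held for a single additional system $E$, with $\delta$ replaced by a constant multiple of
\[
I(A:C|E)+I(A:E|C)+I(C:E|A).
\]
The same argument would then give a five-party inequality, and the restriction of $h$ to $A,B,C,D,E$ would violate it. We do not know whether such a bound is true. Our proof of Lemma \ref{lem:key} needs two disjoint chains, and for that it uses both $E$ and $F$.
\end{rem}

\end{document}
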